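# Fréchet Distance under Transformations: Exponent Three per Degree of Freedom

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem of transforming a polygonal curve $P$ so as to minimize its Fréchet distance to a curve $Q$. For curves with $n$ vertices and transformations with $k$ degrees of freedom, the best known algorithm takes time $\tilde O(n^{3k+4/3})$ (Buchin, Buchin, Huang, Nusser and Wong, 2025). Its authors ask for any non-trivial conditional lower bound for translations in the plane, and suggest $n^6$ as the natural candidate.

We prove this bound and its analogue for every $k$, by letting each degree of freedom select three indices of a search problem.

- *(Continuous distance.)* For every class of affine maps of $\mathbb R^d$, $d\ge2$, with $k$ degrees of freedom, the problem requires time $n^{3k-o(1)}$. This holds if either $3k$-OV or the satisfiability of unrestricted Boolean formulas requires essentially exhaustive search. In the plane, the exponent is 6 for translations, 9 for rigid motions, 12 for similarities and 18 for affine maps.
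- *(Discrete distance.)* The corresponding bound is $n^{2k-o(1)}$. It was known for translations in the plane.
- *(Combinatorial complexity.)* Unconditionally, the feasible transformations can form $\Omega(n^{3k})$ connected components.
- *(Tightness.)* We give an $\tilde O(n^6)$-time algorithm for translations in the plane, and an $O(n^{3k+\varepsilon})$-time decision algorithm for rationally parameterized classes with $k\ge3$.

## 1 Introduction

How similar are two curves if their position, orientation or size does not matter? A standard answer is to fix a class $\mathcal T$ of transformations and compute
$$\delta^*=\inf_{T\in\mathcal T} d_F(T(P),Q),$$
where $d_F$ is the Fréchet distance. This quantity is used, for example, to compare handwritten characters.

For fixed curves, $d_F$ can be computed in time $\tilde O(n^2)$ [AG95], where $\tilde O$ hides polylogarithmic factors. Transformations make the known algorithms far slower. Alt, Knauer and Wenk [AKW01] handle translations in the plane in time $\tilde O(n^8)$, and Wenk [Wen02] handles $k$ degrees of freedom in time $\tilde O(n^{3k+2})$. More than twenty years later, Buchin et al. [BBH+25] improved the decision versions to $\tilde O(n^{22/3})$ and $\tilde O(n^{3k+4/3})$. All these algorithms pay a factor $n^3$ per degree of freedom. Is that price necessary?

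The factor comes from an arrangement of $n^3$ surfaces in the space of transformations. A large arrangement does not by itself make a problem hard, since an algorithm need not inspect it, so one looks for conditional lower bounds. For the *discrete* Fréchet distance under translations in the plane, Bringmann, Künnemann and Nusser [BKN21] prove an $n^{4-o(1)}$ bound from 4-OV. They leave higher dimensions and other transformations open. Their construction relies on traversals that jump between vertices, and Buchin et al. [BBH+25, Section 6] pose the continuous case as an open problem. We give lower bounds for all of these settings.

**Further Related Work.** Our approach comes from the work of Künnemann and Nusser [KN21] on polygon placement. There, each degree of freedom chooses one summand of a $k$SUM instance. Nonlinear geometry is made additive by a separation of scales, as in $(M+a)(1+c/M)\approx M+a+c$, and the complementary algorithm is a sweep in rank space that is processed offline. We use all three ideas.

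Abboud et al. [AHVW16] introduced the satisfiability of formulas and branching programs as a basis for lower bounds. Abboud and Bringmann [AB18] simulate formulas by the Fréchet distance of fixed curves. Rucklidge [Ruc96] proves combinatorial lower bounds for the Hausdorff distance under transformations. On the real line, the Fréchet distance under translation or scaling takes time $\tilde O(n^{8/3})$ [BCD+25], so our restriction to $d\ge2$ is needed.

### 1.1 Our Results and Technical Overview

A class $\mathcal T$ of affine maps of $\mathbb R^d$ *has $k$ degrees of freedom* if it contains maps $T_\theta$, for $\theta$ in a neighborhood of $0\in\mathbb R^k$, such that $T_0$ is the identity and $\theta\mapsto T_\theta$ is continuously differentiable with injective derivative at $0$. The class may contain any other affine maps as well.

The Formula-SAT Hypothesis says that the satisfiability of Boolean formulas of size $s$ on $V$ variables cannot be decided in time $2^{(1-\varepsilon)V}\mathrm{poly}(s)$. The $K$-OV Hypothesis is the analogous statement for finding $K$ orthogonal vectors. Section 2.2 gives the details. We do not assume SETH or 3SUM.

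**Theorem 1.1.** *Let $d\ge2$ and let $\mathcal T$ have $k\ge1$ degrees of freedom. Under either the Formula-SAT Hypothesis or the $3k$-OV Hypothesis, the Fréchet distance under $\mathcal T$ cannot be computed in time $O(n^{3k-\varepsilon})$ for any $\varepsilon>0$. This holds even for deciding whether $\delta^*<\delta$, given $\delta\ne\delta^*$, when all input numbers are rationals with $O(\log n)$ bits.*

**Theorem 1.2.** *The same holds for the discrete Fréchet distance, with $2k$ in place of $3k$.*

The construction also has an unconditional consequence.

**Theorem 1.3.** *For $\mathcal T$ as above, there are curves with $O(n)$ vertices and a threshold $\delta$ such that $\{T\in\mathcal T: d_F(T(P),Q)\le\delta\}$ has $\Omega(n^{3k})$ connected components. For the discrete distance, the bound is $\Omega(n^{2k})$.*

To prove these theorems, we first make $\delta$ so large that balls of radius $\delta$ behave like halfspaces. The task then becomes to move $P$ so that it visits given halfspaces in a given order. Next we force $T$ to be very close to the identity, so that it acts on a tiny piece of $P$ almost as a translation. In this way all degrees of freedom are treated alike.

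The central step is to read three base-$n$ digits from one coordinate of a translation using only $O(n)$ vertices. The top digit selects one of $n$ pieces of the curve. The other two select a pair of halfspaces that one edge of this piece meets in the wrong order.

**Algorithmic Results and Tightness.** The exponent in Theorem 1.1 cannot be raised for translations in the plane, nor for rationally parameterized classes with $k\ge 3$.

**Theorem 1.4.** *The Fréchet distance under translations in the plane can be computed deterministically in time $O(n^6\log^6n)$.*

**Theorem 1.5.** *Let $k\ge3$ and $\mathcal T=\{T_\theta:\theta\in\mathbb R^k\}$, where the coefficients of $T_\theta$ are fixed rational functions whose denominators have no real zeros. For every $\varepsilon>0$, given $\delta\neq\delta^*$, we can decide whether $\delta^*<\delta$ in expected time $O(n^{3k+\varepsilon})$.*

Passing to a dense subset of $\mathcal T$ does not change $\delta^*$, so Theorem 1.5 covers rigid motions. In the plane we obtain the following exponents.

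| Class | $k$ | Upper bound [BBH+25] | Our upper bound | Our lower bound |
|---|---|---|---|---|
| rotations, or scalings | 1 | $4+1/3$ | – | 3 |
| translations | 2 | $7+1/3$ | $6$ | 6 |
| rigid motions | 3 | $10+1/3$ | $9+\varepsilon$ | 9 |
| similarities | 4 | $13+1/3$ | $12+\varepsilon$ | 12 |
| affine maps | 6 | $19+1/3$ | $18+\varepsilon$ | 18 |

### 1.2 Outlook and Open Problems

Our instances have a relative gap of only $1/\mathrm{poly}(n)$. It would be interesting to determine how the cost of a $(1+\varepsilon)$-approximation depends on $\varepsilon$ and $k$. The reduction also needs balls that imitate halfspaces of many directions, so it says nothing about the $L_1$ and $L_\infty$ norms. Finally, our curves intersect themselves heavily. Do the bounds persist for simple curves in the plane?

## 2 Preliminaries

### 2.1 Notation and Conventions

We write $[n]=\{1,\dots,n\}$ and $\lfloor x\rceil=\lfloor x+\frac12\rfloor$. The norm $|\cdot|$ is Euclidean, $e_1,\dots,e_d$ is the standard basis, and halfspaces are closed. Constants may depend on $d$ and $\mathcal T$.

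The Fréchet distance is the smallest maximum distance that can be achieved by traversing both curves simultaneously and monotonically. In the discrete version, the traversals jump from each vertex to the next. Our reductions run on a word RAM. Our algorithms run on a real RAM that can compute and compare roots of polynomials of constant degree.

### 2.2 Hardness Assumptions

**Hypothesis 2.1 (Formula-SAT).** *There is no $\varepsilon>0$ such that the satisfiability of formulas over $\{\wedge,\vee,\neg\}$ with $V$ variables and size $s$ can be decided in time $2^{(1-\varepsilon)V}\mathrm{poly}(s)$.*

In $K$-OV we are given $K$ lists of $n$ vectors in $\{0,1\}^D$. We must choose one vector per list so that in every coordinate some chosen vector is zero.

**Hypothesis 2.2 ($K$-OV).** *There is no $\varepsilon>0$ such that $K$-OV can be solved in time $n^{K-\varepsilon}\mathrm{poly}(D)$.*

Refutations of several classical hypotheses were announced in late 2026, including 3SUM [AV26] and ETH, and hence SETH; see [Fis26]. ETH and SETH concern CNF formulas of bounded width. We know of no refutation of Hypothesis 2.1 or 2.2, and either one suffices for us.

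We reduce from a common generalization, which we call **$K$-Formula**. The input is a number $n$ and a formula $\Phi$ with binary $\wedge$- and $\vee$-gates and $s$ leaves. Each leaf is a condition "$i_j\in X$", with $j\in[K]$ and its own set $X\subseteq\{0,\dots,n-1\}$. The question is whether some $(i_1,\dots,i_K)\in\{0,\dots,n-1\}^K$ satisfies $\Phi$.

**Lemma 2.3.** *An $n^{K-\varepsilon}\mathrm{poly}(s)$-time algorithm for $K$-Formula refutes both hypotheses.*

*Proof.* A $K$-OV instance is a conjunction of $D$ disjunctions of $K$ leaves each. For Formula-SAT, push the negations to the variables and split the variables into $K$ blocks of size at most $\lceil V/K\rceil$. Let $i_j$ encode the assignment to block $j$. Every literal is then a leaf, with $n=2^{\lceil V/K\rceil}$. ∎

We may assume that $n$ exceeds any given constant. Indeed, $\Phi$ is monotone, so adding indices that belong to no set $X$ does not change the answer.

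### 2.3 Basic Geometric Facts

A curve $P$ *visits* a list of halfspaces $H_1,\dots,H_m$ if there are parameters $t_1\le\dots\le t_m$ with $P(t_i)\in H_i$. This is a form of ordered stabbing [GHMS93]. The visit has *clearance* $\eta$ if each $H_i$ contains the ball of radius $\eta$ around $P(t_i)$. We often use that a polygonal curve avoids a halfspace whenever all its vertices do.

**Lemma 2.4 (Halfspace Lemma).** *Let $H_i=\{x:\langle u_i,x\rangle\ge h_i\}$ with $|u_i|=1$ and $|h_i|\le2$. Let $0<\eta\le1$ and $\delta=16/\eta$. Choose $c_i$ within distance $\eta/4$ of $(h_i+\delta+\eta/4)u_i$, and let $Q=(0,c_1,0,c_2,\dots,0,c_m,0)$. Then every curve $P$ satisfies the following.*

1. *If $d_F(P,Q)\le\delta$, then $P$ visits $H_1,\dots,H_m$.*
2. *If $P$ lies within distance $2$ of the origin and visits the list with clearance $\eta$, then $d_F(P,Q)\le\delta-\eta/4$.*

*The same holds for the discrete distance, with all visits taking place at vertices.*

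*Proof.* The ball of radius $\delta$ around $c_i$ lies in $H_i$, which gives (1).

For (2), let $x$ be the point that visits $H_i$. Its squared distance from $(h_i+\delta+\eta/4)u_i$ is at most $(\delta-3\eta/4)^2+4\le(\delta-\eta/2)^2$. Hence $|x-c_i|\le\delta-\eta/4$. Let $Q$ wait at the origin while $P$ moves, and let $P$ wait at $x$ while $Q$ goes to $c_i$ and back. ∎

For the algorithms, let $P=(p_0,\dots,p_n)$ and $Q=(q_0,\dots,q_n)$ with $n\ge2$, subdividing edges if necessary. We call the pairs $(i,j)\in[n]^2$ *cells*. The *door* from $(i,j)$ to $(i+1,j)$ is the interval of parameters in $[0,1]$ at which the edge $q_{j-1}q_j$ is within distance $\delta$ of $p_i$. The door from $(i,j)$ to $(i,j+1)$ is defined symmetrically.

A *staircase* leads from $(1,1)$ to $(n,n)$ by such horizontal and vertical steps. A *run* is a sequence of consecutive steps in one direction. It is *passable* if one can pick nondecreasing values from its doors. Convexity of the free space in each cell gives the following.

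**Fact 2.5 ([AG95]).** *We have $d_F(P,Q)\le\delta$ if and only if $|p_0-q_0|\le\delta$, $|p_n-q_n|\le\delta$, and some staircase has only passable runs.*

## 3 Two Digits per Degree of Freedom: The Discrete Case

We treat both distances together. Let $g=2$ in the discrete case and $g=3$ in the continuous case. When $g=2$, all visits are required to take place at vertices. Set
$$N=n^5,\qquad M=100N^2,\qquad R=10M.$$
Let $\mu\in\{n,n^2,\dots,n^g\}$. Let $F\subseteq\{0,\dots,\mu-1\}$ be given as a union of at most $n$ disjoint integer intervals $[\gamma,\gamma']$.

**Definition 3.1.** A *test* for $(\mu,F)$ consists of a curve $G$ in the plane and a list of halfplanes $H_1,\dots,H_m$, both of size $O(n)$. The curve starts and ends at the origin and stays within distance $2R$ of it. We have $H_1=\{x\ge R\}$ and $H_m=\{x\le-R\}$, and all boundary lines are within distance $R$ of the origin. For every $\tau\in[-N,N]^2$ we require:

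- **(a)** If $\tau_x$ is an integer in $[0,n^g)$ and $\tau_x\bmod\mu\notin F$, then $G+\tau$ visits the list with clearance $1/25$.
- **(b)** If $G+\tau$ visits the list, then $\lfloor\tau_x\rceil\bmod\mu\notin F$.

Both of our tests are built from an integer *spacing* $\Delta\le n^4$ and a *core*, which is a constant-length sequence of points with $x\in\{0,M\}$ and $|y|\le 2M$. The *row* $\alpha$ starts at the origin, passes through
$$(R+\tfrac14,\,0),\quad\text{the core},\quad(-R-\Delta+\tfrac34,\,0),$$
all shifted by $(-\alpha,0)$, and returns to the origin. We call the first and the last shifted point the *entry* and the *exit*. The curve $G$ consists of the rows $\alpha=(n-1)\Delta,\dots,\Delta,0$, in this order.

**Lemma 3.2 (Row Lemma).** *Let $\tau\in[-N,N]^2$. If $G+\tau$ visits $H_1,\dots,H_m$, then all visits lie in a single row $\alpha$, and $t=\tau_x-\alpha\in[-\frac14,\Delta-\frac34]$. Moreover, the entry of this row lies in $H_1$ and $H_1$ is visited on an edge incident to it. The same holds for the exit and $H_m$.*

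*Conversely, if $t=\tau_x-\alpha\in[0,\Delta-1]$, then the entry and exit of row $\alpha$ lie in $H_1$ and $H_m$ with clearance $\frac14$.*

*Proof.* The only vertices that can lie in $H_1$ are entries, and the entry of row $\alpha$ does so exactly if $\tau_x\ge\alpha-\frac14$. The only vertices that can lie in $H_m$ are exits, and the exit of row $\alpha'$ does so exactly if $\tau_x\le\alpha'+\Delta-\frac34$. If $H_1$ is visited in row $\alpha$ and $H_m$ in row $\alpha'$, then $\alpha'\le\alpha$ by the order of the rows. The two inequalities exclude $\alpha'\le\alpha-\Delta$. The converse is immediate. ∎

**Lemma 3.3.** *For $g=2$, there is a test for every $(\mu,F)$.*

*Proof.* Take $\Delta=\mu$ and the core $(M,0),(0,0)$. Between $H_1$ and $H_m$, list the intervals $[\gamma,\gamma']$ in decreasing order, each as the pair
$$\{x\le M+\gamma-\tfrac34\},\quad\{x\ge\gamma'+\tfrac34\}.$$

For (a), use the row with $t=\tau_x\bmod\mu$, which exists because $n\mu\ge n^2$. Visit the pairs with $\gamma>t$ at the vertex with $x=M+t$. Then visit the pairs with $\gamma'<t$ at the vertex with $x=t$. The clearance is $\frac14$.

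For (b), take the row given by Lemma 3.2 and suppose that $\lfloor t\rceil\in[\gamma,\gamma']$. The first halfplane of this pair contains neither the entry nor the vertex with $x=M+t$. The second contains neither the vertex with $x=t$ nor the exit. So they cannot be visited in order between the entry and the exit. ∎

## 4 Three Digits per Degree of Freedom: The Continuous Case

In the continuous case an edge can compare two halfplanes with each other. This yields the third digit.

**Lemma 4.1.** *For $g=3$, there is a test for every $(\mu,F)$.*

### Construction

Take $\Delta=n\mu$. The core runs twice through the sequence
$$(0,-2M),\ (0,2M),\ (M,2M),\ (M,-2M).$$
With $t=\tau_x-\alpha$, the core of the translated row $\alpha$ has four vertical edges $E_1,\dots,E_4$. The edges $E_1,E_3$ go up at $x=t$, and $E_2,E_4$ go down at $x=M+t$.

Let $\beta$ range over $\{0,\mu,\dots,(n-1)\mu\}$. Between $H_1$ and $H_m$ we list the following halfplanes, from top to bottom:
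$$
\begin{aligned}
A&:\ y\ge 2x-M+\tfrac34,\\
I_\beta&:\ y\le x-M+\beta-2\beta x/M&&\text{for all $\beta$, in decreasing order},\\
J_{\gamma,\gamma'}&:\ y\ge\tfrac34-\gamma+(\gamma+\gamma')x/M&&\text{for all intervals of $F$, in increasing order},\\
L_\beta&:\ y\le-x+\beta-2\beta x/M&&\text{for all $\beta$, in decreasing order},\\
Z&:\ y\ge-2x+M+\mu-\tfrac14.
\end{aligned}
$$

The terms with denominator $M$ implement the linearization of [KN21]: they contribute an integer at $x\approx M$ but hardly depend on $t$. For $|t|\le N$, the boundary lines meet the vertical edges at the following heights, each up to an error of $2N^2/M=1/50$.

| Edge | Earlier halfplane | Later halfplane |
|---|---|---|
| $E_1$ (up) | $A$: $\ -M+2t+\frac34$ | $I_\beta$: $\ -M+t+\beta$ |
| $E_2$ (down) | $I_\beta$: $\ t-\beta$ | $J_{\gamma,\gamma'}$: $\ \gamma'+\frac34$ |
| $E_3$ (up) | $J_{\gamma,\gamma'}$: $\ \frac34-\gamma$ | $L_\beta$: $\ \beta-t$ |
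| $E_4$ (down) | $L_\beta$: $\ -M-t-\beta$ | $Z$: $\ -M-2t+\mu-\frac14$ |

All these heights have absolute value at most $M+4N$, while the edges extend beyond $\pm1.9M$.

### Correctness

*Proof of (a).* Since $n\Delta\ge n^3$, some row has $t=\beta_0+r$, where $\beta_0$ is one of the values $\beta$ and $r=\tau_x\bmod\mu\notin F$. We use the entry of this row, the following four points, and the exit.

1. On $E_1$ at height $-M+2t+\frac78$, visit $A$ and all $I_\beta$ with $\beta>\beta_0$. These satisfy $\beta\ge t+1$.
2. On $E_2$ at height $r-\frac18$, visit all $I_\beta$ with $\beta\le\beta_0$, and then all $J_{\gamma,\gamma'}$ with $\gamma'\le r-1$.
3. On $E_3$ at height $-r-\frac18$, visit all $J_{\gamma,\gamma'}$ with $\gamma\ge r+1$, and then all $L_\beta$ with $\beta\ge\beta_0$.
4. On $E_4$ at height $-M-2t+\mu-\frac18$, visit all $L_\beta$ with $\beta<\beta_0$, and then $Z$. These $\beta$ satisfy $\beta\le t-\mu$.

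Because $r\notin F$, this covers the whole list in order. By the table, every vertical margin is at least $\frac18-\frac1{50}>\frac1{10}$. All slopes have absolute value at most $2$, so the clearance is at least $1/(10\sqrt5)>1/25$. ∎

*Proof of (b).* Take the row given by Lemma 3.2. Then $0\le\lfloor t\rceil<n\mu$, and we write $\lfloor t\rceil=\beta+r$ with $r=\lfloor\tau_x\rceil\bmod\mu$. Suppose that $r$ lies in an interval $[\gamma,\gamma']$ of $F$. Then
$$-\tfrac12\le\gamma-\tfrac12\le t-\beta\le\gamma'+\tfrac12\le\mu-\tfrac12.$$
Write $I=I_\beta$, $J=J_{\gamma,\gamma'}$ and $L=L_\beta$. By these inequalities, the two entries in each line of the table differ by at least $\frac14>\frac2{50}$, in such a way that *each edge leaves its later halfplane before it enters its earlier one*.

The point visiting $H_1$, the entry and the first core vertex all lie outside $A$. Hence $A$ is visited no earlier than the first point of $E_1\cap A$. From that point on, the curve avoids $I$ on the rest of $E_1$ and on the top edge. So $I$ is visited no earlier than the first point of $E_2\cap I$. In the same way, $J$ is visited no earlier than the first point of $E_3\cap J$, and $L$ no earlier than the first point of $E_4\cap L$.

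The rest of $E_4$ avoids $Z$. So do the exit and the point visiting $H_m$, since they have $x\le-R$ and $|y|\le3M$. Thus $Z$ cannot be visited between $L$ and $H_m$, a contradiction. ∎

This proves Lemma 4.1.

## 5 Lower Bounds for $k$ Degrees of Freedom

Let $K=gk$, and let $\Phi$ be an instance of $K$-Formula with $s$ leaves. We construct a curve $P$ in the unit ball and a list $\Pi$ of halfspaces.

### Reduction

Set
$$\kappa=\frac1{3600s^2},\qquad\sigma=\frac{\kappa}{NR},\qquad\lambda=\sigma n^4,\qquad\eta=\frac\sigma{100}.$$
We call an affine map *small* if it moves every point of the unit ball by at most $\sigma N$.

**Reading indices from a map.** The *sites* are the $d+1$ points $0,e_1/4,\dots,e_d/4$. The numbers $(T(a)-a)_c$, for sites $a$ and $c\in[d]$, are coordinates on the space of affine maps. We can therefore fix $k$ of them, $\varphi_1,\dots,\varphi_k$, such that $\theta\mapsto(\varphi_h(T_\theta))_{h\in[k]}$ has an invertible derivative at $0$.

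For an affine map $T$, put $z_h=\lfloor\varphi_h(T)/\sigma\rceil$. We say that $T$ *selects* the indices
$$i_{g(h-1)+\ell}=\big\lfloor (z_h\bmod n^\ell)/n^{\ell-1}\big\rfloor\qquad(h\in[k],\ \ell\in[g]).$$
A leaf that refers to this index is equivalent to a condition $z_h\bmod\mu\notin F$, where $\mu=n^\ell$ and $F$ is a union of at most $n$ intervals.

**Labels.** For $c\in[d]$, let $c'=(c\bmod d)+1$. We use at most $3s$ unit vectors as *labels*, each close to a direction $\pm e_c$ that we may prescribe. The $b$-th label is
$$w=\pm\frac{(1-\xi^2)e_c+2\xi e_{c'}}{1+\xi^2},\qquad\xi=\frac b{30s}.$$
Distinct labels have distance at least $1/(30s)$, so their inner product is at most $1-2\kappa$. The *cap* of $w$ is the halfspace $S_w=\{x:\langle w,x\rangle\ge1-\kappa\}$.

For each subformula $\psi$, we now define a list $\Pi(\psi)$ and a curve $\Gamma(\psi)$ that starts and ends at the origin.

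**Leaves.** Let $\psi$ be the condition $z_h\bmod\mu\notin F$, where $\varphi_h(T)=(T(a)-a)_c$. Take a test $G,H_1,\dots,H_m$ for $(\mu,F)$, and define
$$\iota(x,y)=a+\sigma(xe_c+ye_{c'}),\qquad\pi(p)=\big((p-a)_c,(p-a)_{c'}\big)/\sigma.$$
Shrink each $H_i$ by moving its boundary by $1/50$, and let $\hat H_i$ be the preimage of the result under $\pi$. Take new labels $w^-$ close to $-e_c$ and $w^+$ close to $e_c$, and set
$$\Gamma(\psi)=(0,\ w^-,\ \iota(G),\ w^+,\ 0),\qquad\Pi(\psi)=(S_{w^-},\hat H_1,\dots,\hat H_m,S_{w^+}).$$

**Gates.** We assign a *deep point* to every halfspace. For a cap, this is its label. The boundary of $\hat H_i$ passes within $\sigma(R+1)$ of $a$, so one of the points $a\pm e_c/4$, $a\pm e_{c'}/4$ lies in $\hat H_i$ with clearance $1/8$, and we choose it. The *bypass* $W(\psi)$ starts at the origin, runs through the deep points of $\Pi(\psi)$ in order, and returns to the origin.

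Write $\Gamma_j,\Pi_j,W_j$ for the objects of a child $\psi_j$, and denote concatenation by juxtaposition. For $\psi=\psi_1\wedge\psi_2$, set
$$\Gamma(\psi)=\Gamma_1\Gamma_2,\qquad\Pi(\psi)=\Pi_1\Pi_2.$$
For $\psi=\psi_1\vee\psi_2$, take a new label $w$, let $Y=(0,w,0)$, and set
$$\Gamma(\psi)=\Gamma_1\,Y\,W_2\,W_1\,Y\,\Gamma_2,\qquad\Pi(\psi)=\Pi_1\,S_w\,\Pi_2.$$
The list $\Pi(\Phi)$ has length $O(ns)$. Each gate adds $O(ns)$ vertices, so $\Gamma(\Phi)$ has $v=O(ns^2)$ vertices.

**Pinning the transformation.** Let $r=\binom{d+1}2$ and $q=v+10r$. For each of the $r$ pairs of sites $\{a,a'\}$, form a *block* of $4q+2$ vertices by repeating $(a,a')$ exactly $2q+1$ times. The curve $P$ consists of these blocks followed by $\Gamma(\Phi)$. Let $p$ be its number of vertices.

For a pair $\{a,a'\}$, let $U\ni a$ and $U'\ni a'$ be the two disjoint halfspaces whose boundaries are orthogonal to $aa'$ and trisect it. Let $C_a$ list the $2d$ halfspaces that define the cube $a+[-\lambda,\lambda]^d$. With exponents denoting repetition, the list of this block is
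$$(U,U')^q\ \ C_a^{3p}\ \ C_{a'}^{3p}\ \ (U,U')^q.$$
The list $\Pi$ consists of the lists of the blocks followed by $\Pi(\Phi)$. Both $P$ and $\Pi$ have size $O(ns^2)$.

### Correctness

**Lemma 5.1.** *If $T$ is any affine map such that $T(P)$ visits $\Pi$, then $T$ is small.*

*Proof.* While a curve visits $(U,U')^q$, a linear function alternately rises and falls $2q-1$ times. So at least $2q-2$ vertices lie strictly between the first and the last of these visits.

Consider the visits to the cube halfspaces of block $j$. They are preceded by $2j-1$ alternating lists and followed by $2(r-j)+1$ of them. By the choice of $q$,
$$(2j-1)(2q-2)>(j-1)(4q+2),\qquad(2(r-j)+1)(2q-2)>(r-j)(4q+2)+v.$$
Thus these visits take place within block $j$ of the curve, and hence on the segment $T(a)T(a')$.

Group the $3p$ copies of $C_a$ into $p$ consecutive triples. The curve has fewer than $p$ interior vertices, so some triple is visited on a single edge. Take a point that visits a halfspace of the middle copy. For each halfspace of $C_a$, this point lies between two points of that halfspace. It therefore lies in the cube. The same argument applies to $a'$. So the segment $T(a)T(a')$ passes within $O(\lambda)$ of both $a$ and $a'$.

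Now fix a site $a$ and two other sites $a',a''$, which exist because $d\ge2$. We obtain points $b,c=a+O(\lambda)$, $b'=a'+O(\lambda)$ and $c''=a''+O(\lambda)$, and real numbers $\xi,\xi'$, with
$$T(a)=b+\xi(b'-b)=c+\xi'(c''-c).$$
The vectors $b'-b$ and $c''-c$ are $O(\lambda)$-perturbations of two fixed linearly independent vectors, and $|b-c|=O(\lambda)$. Hence $\xi=O(\lambda)$ and $T(a)=a+O(\lambda)$. This holds for every site, so $T$ moves the points of the unit ball by $O(\lambda)$. For large $n$, this is at most $n\lambda=\sigma N$. ∎

**Lemma 5.2.** *Let $T$ be small and let $\psi$ be a subformula.*

1. *If $T(\Gamma(\psi))$ visits $\Pi(\psi)$, then the indices selected by $T$ satisfy $\psi$.*
2. *If they satisfy $\psi$ and every $\varphi_h(T)/\sigma$ is an integer in $[0,n^g)$, then $T(\Gamma(\psi))$ visits $\Pi(\psi)$ with clearance $\eta$.*

*Proof.* Every vertex of $P$ is a label or has norm at most $1/2$, and $T$ moves it by at most $\kappa/2$. This implies:

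$(*)$ The cap $S_w$ contains $T(w)$ with clearance $\kappa/2$, and it contains the image of no vertex different from $w$.

Also, $T(W(\psi))$ always visits $\Pi(\psi)$ with clearance $\eta$. We proceed by induction on $\psi$.

*Leaves.* Put $\tau=\pi(T(a))$. Then $\tau\in[-N,N]^2$ and $\tau_x=\varphi_h(T)/\sigma$. The linear part of $T$ differs from the identity by at most $2\sigma N$ in operator norm. Hence every point $u$ on $G$ satisfies
$$|\pi(T(\iota(u)))-(u+\tau)|\le2\sigma N\cdot2R=4\kappa<\tfrac1{100}.$$
Claim (2) follows from property (a) of the test and $(*)$, because $\frac1{25}-\frac1{50}-\frac1{100}=\frac1{100}$.

For (1), let $x$ be the point that visits $S_{w^-}$. By $(*)$, it lies on an edge incident to $T(w^-)$. Since $|x|\le1+\kappa/2$, we have $|x-w^-|^2\le4\kappa$, and so $x_c<-1/2$. The points $x$, $T(w^-)$ and $T(a)$ all lie outside $\hat H_1$. Thus $\hat H_1$ is visited after the start of $T(\iota(G))$. Symmetrically, $\hat H_m$ is visited before its end. So $T(\iota(G))$ visits $\hat H_1,\dots,\hat H_m$. By the displayed estimate, $G+\tau$ visits $H_1,\dots,H_m$, and property (b) gives (1).

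*Conjunctions.* Each list $\Pi_j$ starts and ends with a cap whose label was introduced within $\psi_j$. By $(*)$, the curve of the other child avoids these caps. So $\Pi_j$ must be visited on $T(\Gamma_j)$, which gives (1). Claim (2) is immediate.

*Disjunctions.* The cap $S_w$ is visited on one of the two copies of $T(Y)$, and $T(Y)$ meets no other cap. If it is visited on the first copy, then $\Pi_1$ is visited on $T(\Gamma_1)$. If it is visited on the second, then $\Pi_2$ is visited on $T(\Gamma_2)$. This gives (1). For (2), use the part $\Gamma_1YW_2$ if $\psi_1$ holds, and the part $W_1Y\Gamma_2$ if $\psi_2$ holds. ∎

*Proof of Theorems 1.1 and 1.2.* Apply Lemma 2.4 to $\Pi$ and $\eta$ to obtain $Q$ and $\delta$. Both curves have $O(ns^2)$ vertices. Their coordinates can be chosen rational with $O(\log(ns))$ bits and computed in time $\tilde O(ns^2)$.

Suppose that $\Phi$ is satisfiable. Combine the satisfying indices, as digits, into integers $z_1,\dots,z_k\in[0,n^g)$. By the inverse function theorem, for large $n$ there is a $\theta$ with $|\theta|=O(\sigma n^3)$ and $\varphi_h(T_\theta)=\sigma z_h$ for all $h$. The map $T_\theta$ moves the points of the unit ball by $O(\sigma n^3)\le\lambda/2$. Each block therefore visits its list with clearance $\eta$, using its middle pair of vertices for the cubes. Lemma 5.2 handles $\Pi(\Phi)$, and Lemma 2.4 gives $\delta^*\le\delta-\eta/4$.

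Conversely, suppose that some affine map $T$ achieves distance at most $\delta$. Then $T(P)$ visits $\Pi$, and $T$ is small by Lemma 5.1. The list $\Pi(\Phi)$ starts with a cap, so by $(*)$ it is visited on $T(\Gamma(\Phi))$. By Lemma 5.2, $\Phi$ is satisfiable.

Thus $\delta^*\le\delta-\eta/4$ if $\Phi$ is satisfiable, and $\delta^*\ge\delta$ otherwise. An algorithm with exponent $K-\varepsilon$, where without loss of generality $\varepsilon<1$, distinguishes these cases at the threshold $\delta-\eta/8$ in time $n^{K-\varepsilon}\mathrm{poly}(s)$. Lemma 2.3 completes the proof. ∎

*Proof of Theorem 1.3.* Let $n$ be even, and let $\Phi$ say that the lowest digit of every $z_h$ is even. Then $s=k$, so the curves have $O(n)$ vertices. By the previous proof, every vector of even integers in $[0,n^g)^k$ equals $(\varphi_h(T)/\sigma)_h$ for some feasible $T\in\mathcal T$. No feasible $T$ makes any $\varphi_h(T)/\sigma$ an odd integer. Since the $\varphi_h$ are continuous, there are at least $(n^g/2)^k$ components. ∎

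## 6 Algorithm for Translations in the Plane

We reduce to the following problem, which we call **Offline Prefix Reachability**. We are given a planar acyclic digraph of size $O(m^2)$ with a designated source and sink. Some edges are *switches*. Each switch owns an *opening* and a *closing* token, and there are $m$ tokens in total. We are also given an initial order of the tokens and a sequence of $U=O(m^2)$ swaps of adjacent tokens.

In the *state* $(h,\rho)$, we consider the first $\rho$ tokens after $h$ swaps. A switch is present if this prefix contains its opening token but not its closing token. The task is to decide whether the source reaches the sink in some state.

**Lemma 6.1.** *Deciding $\delta^*\le\delta$ for translations in the plane reduces in time $O(n^6\log n)$ to Offline Prefix Reachability with $m=\Theta(n^3)$.*

**Lemma 6.2.** *Offline Prefix Reachability can be solved in time $O(m^2\log^4m)$.*

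*Proof of Theorem 1.4.* The two lemmas give an $O(n^6\log^4n)$-time decision procedure. After testing $\delta^*=0$, we apply parametric search [Meg83]. With parallel sorting [Col88], the reduction below depends on $\delta$ only through $O(\log n)$ rounds of $O(n^6)$ comparisons. The outcome of each comparison changes at $O(1)$ computable values of $\delta$.

We maintain bounds $\delta_0<\delta^*\le\delta_1$. In each round, a binary search with $O(\log n)$ decision calls shrinks $(\delta_0,\delta_1)$ until all comparisons of the round are constant on it. At the end, the answer is the same throughout $(\delta_0,\delta_1)$. It is negative just above $\delta_0$, so $\delta^*=\delta_1$. ∎

### 6.1 Reduction to Rank Space

*Proof of Lemma 6.1.* We may assume that all edges of the curves have positive length. Like [BBH+25], we refine each cell into a grid. Our grid lines record where the current runs began.

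Cell $(i,j)$ has the vertices $(i,j;a,b)$ for $a\in[i]$ and $b\in[j]$. Within a cell there are edges that decrease $a$ by one, drawn upwards, and edges that decrease $b$ by one, drawn to the right. Call a run *line-passable* if it is passable when its doors are taken on the whole supporting line instead of in $[0,1]$. We add the following switches.

- The switch $(i,j;a,1)\to(i+1,j;a,j)$ is present if the door from $(i,j)$ to $(i+1,j)$ is nonempty and the run from $(a,j)$ to $(i+1,j)$ is line-passable.
- The switch $(i,j;1,b)\to(i,j+1;i,b)$ is present if the door from $(i,j)$ to $(i,j+1)$ is nonempty and the run from $(i,b)$ to $(i,j+1)$ is line-passable.
- Two switches, from the source to $(1,1;1,1)$ and from $(n,n;1,1)$ to the sink, express the two endpoint conditions of Fact 2.5.

The graph is planar and acyclic. It has size $O(n^4)$ and $\Theta(n^3)$ switches.

A staircase as in Fact 2.5 gives a path from the source to the sink: keep $a$ fixed along horizontal runs and $b$ along vertical runs. Conversely, a path induces a staircase. Along the path, $a$ never exceeds the column in which the current horizontal run began, and likewise for $b$. So all runs are line-passable and all doors are nonempty. Clamping the chosen values to $[0,1]$ keeps them ordered and inside their doors. Thus the source reaches the sink if and only if $d_F(P+\tau,Q)\le\delta$.

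A run is line-passable exactly if every pair of its doors, on the line, admits values in the right order. For one pair, the translations with this property form a closed convex set that is invariant along the line. This set is a strip, possibly degenerate or empty. After sorting the strip boundaries, we obtain the strip of each run in constant time from two shorter runs and one pair. A door is nonempty on the Minkowski sum of a segment and a disk. Hence each switch is present on a compact convex region bounded by $O(1)$ segments and circular arcs.

We sweep a vertical line through the plane of translations. The opening and closing tokens of a switch take as values the lowest and highest $y$-coordinate of its region on this line. If the line misses the region, they take the values $+\infty$ and $-\infty$, respectively. We sort the tokens by value, placing opening tokens first in case of ties and breaking further ties by index.

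For a point at height $y$, take the prefix of all tokens below $y$ and all opening tokens at $y$. It yields exactly the switches present at that point. Conversely, the switches given by any prefix are all present at the height of its last token, and there are none if that height is infinite.

Two tokens change order at only $O(1)$ positions of the line. We sort all these positions and go through them and the open intervals between them. At each transition we know which pairs change order, and we repeatedly swap such a pair that is adjacent. Intermediate orders need care, so we choose them to be sorted by the values at the event position itself. To do so, we treat tokens that jump from or to infinity separately. When a region appears, we first move its closing token from the front to its place, and then its opening token from the back. When it disappears, we reverse this. We perform these moves while the other finite tokens are in their order for the event position, and treat the regions one at a time.

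During such a move, an opening token is never before its place and a closing token is never after its place. Every state therefore yields a subset of the switches present at some translation. Each of the $O(m)$ jumps costs $O(m)$ swaps, so there are $O(m^2)$ swaps in total. ∎

### 6.2 Compressing Planar Graphs

Goranci, Henzinger and Peng [GHP20] show that reachability among $b$ terminals of a planar digraph is preserved by a minor of size $O(b^2\log b)$. They combine Thorup's decomposition [Tho04] with a count of branchings due to Coppersmith and Elkin [CE06]. We need a fast version of their construction.

**Lemma 6.3.** *Given a planar acyclic digraph of size $\nu$ with $b\ge2$ terminals, we can reduce it to size $O(b^2\log^2\nu)$ in time $O((\nu+b^2)\log\nu)$, preserving reachability among the terminals. The only operations used are deletions and the suppression of non-terminals with in- and out-degree one.*

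*Proof.* Order the out-edges of every vertex. The *canonical* path from $u$ to $v$ always takes the first edge whose head reaches $v$. Subpaths of canonical paths are canonical. Tree paths of a depth-first search that respects the order are canonical too, because in an acyclic graph everything reachable from a finished vertex is finished.

It suffices to find the union of $O(b\log\nu)$ canonical paths that preserves reachability and in which every edge lies on a path between terminals. Two canonical paths meet in at most one subpath, so they merge at most once and split at most once. After suppression, the union has size $O(b^2\log^2\nu)$.

*Layers.* Add a root with one edge into each weakly connected component, and let $V_0$ consist of the root. For odd $i$, let $V_i$ be the set of vertices reachable from $V_{i-1}$. For even $i$, let it be the set of vertices that reach $V_{i-1}$. Put $L_i=V_i\setminus V_{i-1}$. Odd layers are closed under successors, and even layers under predecessors. Edges join equal or consecutive layers. So the set $Z(u,v)$ of vertices on paths from $u$ to $v$ lies in the layers of $u$ and $v$, and hence in some $L_i\cup L_{i+1}$.

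We build a spanning tree, ignoring directions. In an odd layer $L_i$, run depth-first searches from the heads of the edges leaving $V_{i-1}$, and attach each search tree by such an edge. In an even layer, the parent of a vertex is the head of its first out-edge that ends in $V_i$. Every path to the root then meets each layer in a canonical path.

*Separators.* In a planar graph with a rooted spanning tree and vertex weights, one can find in linear time three root paths whose removal leaves components of at most half the weight [Tho04, Lemma 2.3]. For each $i$, we apply this recursively to the components of $L_i\cup L_{i+1}$, and call the components that arise *pieces*. The root used for a piece is the contraction of $V_{i-1}$ and all earlier separators, which together form a subtree. The recursion has depth $O(\log\nu)$ and takes time $O(\nu\log\nu)$ in total. Each separator consists of at most six canonical paths.

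*Choosing the paths.* Let $S$ be a separator path of a piece. Within the piece, let $f(u)$ be the first vertex of $S$ reachable from $u$, and let $l(v)$ be the last vertex of $S$ that reaches $v$. Both functions can be computed in linear time. So can two forests that contain the canonical paths of the piece from $u$ to $f(u)$ and from $l(v)$ to $v$. In the first forest, each vertex outside $S$ takes its first out-edge that preserves $f$. The second arises from depth-first searches started at the vertices of $S$, from last to first.

For each ordered pair $(u,v)$ of terminals in a common $L_i\cup L_{i+1}$, descend through the pieces that contain both, until $f(u)$ is not after $l(v)$ on some separator path $S$. This takes time $O(\log\nu)$. If $u$ reaches $v$, the descent stops at the first piece whose separator meets the connected set $Z(u,v)$. That piece contains all of $Z(u,v)$. Hence the forest paths from $u$ to $f(u)$ and from $l(v)$ to $v$ are canonical in the whole graph.

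We select these two paths and the part of $S$ from $f(u)$ to $l(v)$. For fixed $u$ and $S$, we keep only the longest such part. Each terminal lies in $O(\log\nu)$ pieces, so $O(b\log\nu)$ paths are selected. Their union can be marked in linear time per piece. ∎

### 6.3 The Offline Algorithm

We cut the set of states into nested boxes, much as cuttings are built from levels in [Mat90]. While descending, we compress the graph, in the manner of Eppstein's offline algorithms [Epp94].

*Proof of Lemma 6.2.* A swap *at* $\rho$ exchanges the positions $\rho$ and $\rho+1$. Let $L=\lceil\log_2m\rceil$. Choose $\mathbb Z=B_0\supset B_1\supset\dots\supset B_L$ such that $B_\ell$ is a residue class modulo $2^\ell$ and at most $U/2^\ell$ swaps occur at members of $B_\ell$. To do so, always take the subclass with fewer swaps.

The *bands* of level $\ell$ are the closed intervals between consecutive members of $\{0,m\}\cup(B_\ell\cap[0,m])$. A *box* is the product of an interval of times and a band. The only box of level $L+1$ consists of all states. To split a box of level $\ell+1$, first divide its band into at most two bands of level $\ell$. For each of these, greedily divide the time interval into parts with at most $2^\ell$ swaps at the two ends of the band. The number $n_\ell$ of boxes of level $\ell$ satisfies
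$$n_\ell\le2n_{\ell+1}+2U/4^\ell.$$
By induction, $4^\ell n_\ell\le4^{L+1}+4U=O(m^2)$.

A token is *active* in a box with band $[\rho_1,\rho_2]$ if it has a position in $(\rho_1,\rho_2]$ at some time of the box. A box of level $\ell$ has at most $2^{\ell+1}$ active tokens. A switch is active if one of its tokens is. An inactive switch has the same status in all states of the box.

We store the position history of each token and the sorted list of swaps at each $\rho$. For a child box of level $\ell$, we can then determine in time $O(2^\ell\log m)$ which switches of the parent remain active, and the status of the others.

For each box we compute a planar acyclic graph that contains its active switches and gives the correct answer in each of its states. We start from the parent's graph and fix the switches that have become inactive. We remove the active switches and apply Lemma 6.3, with their endpoints, the source and the sink as terminals. Then we put these switches back. The result arises from the parent's graph by deletions and suppressions, so it is planar and acyclic.

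At level $\ell$, this graph has size $O(4^\ell\log^2m)$ and is computed in time $O(4^\ell\log^3m)$. Each level therefore costs $O(m^2\log^3m)$. A box of level $0$ has only $O(1)$ distinct prefix sets, and we check each by a graph search. ∎

## 7 Algorithm for Three or More Degrees of Freedom

For $k\ge3$ we can afford transitive closures, so planarity is not needed. We use the polynomial partitioning theorem of Guth [Gut15], in the algorithmic form of [AAEZ21]. Given $m$ nonzero polynomials of bounded degree on $\mathbb R^k$ and a constant $D$, it finds in expected time $O(m)$ a nonzero polynomial of degree at most $D$ with the following property. The complement of its zero set has at most $CD^k$ components, and each meets at most $Cm/D$ of the given zero sets. Here $C$ does not depend on $D$.

*Proof of Theorem 1.5.* A run is passable exactly if the greedy choice of smallest values succeeds. For fixed $j$, let $l_i$ be the lower end of the door from $(i,j)$ to $(i+1,j)$, which we call door $i$. For $a\le i$, create a node $(i,j;a)$, which stands for crossing door $i$ at the value $l_a$. Provided that the doors involved are nonempty, it has an edge

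- to $(i+1,j;a)$, if $l_a$ lies in door $i+1$;
- to $(i+1,j;i+1)$, if $l_a\le l_{i+1}$;
- to the first node of the vertical run that starts in cell $(i+1,j)$.

Vertical runs are treated symmetrically. A source leads to the first nodes of the two runs starting in $(1,1)$, and the nodes entering $(n,n)$ lead to a sink. These edges are subject to the endpoint conditions and to their doors being nonempty.

By Fact 2.5, the source reaches the sink if and only if $d_F(T_\theta(P),Q)\le\delta$. There are $O(n^3)$ edges. By quantifier elimination, the presence of each depends on the signs of $O(1)$ nonzero polynomials of bounded degree in $\theta$.

A recursive call holds $m$ undecided polynomials, each attached to an edge, and a graph with $O(m)$ vertices. It computes a partition and treats each component as follows. The polynomials with no zero in the component have a constant sign there and become decided. We fix the edges whose polynomials are all decided, and take the transitive closure of the fixed edges that are present. We keep only the source, the sink and the endpoints of undecided edges, and recurse. The expected time satisfies
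$$t(m)\le CD^k\,t(Cm/D)+O(m^3).$$

When $m=O(1)$, we enumerate the strict sign vectors of the remaining polynomials for which the sink is reachable. We accept if one of them is realized in the intersection of the $O(\log n)$ components chosen along the recursion. This test takes polylogarithmic time by cylindrical algebraic decomposition [BPR06]. For a large enough constant $D$, the total expected time is $O(n^{3k+\varepsilon})$.

If the algorithm accepts, then $\delta^*\le\delta$. If $\delta^*<\delta$, then by continuity the feasible parameters contain an open set. This set has a point outside the finitely many zero sets that occur, so the algorithm accepts. ∎
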